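\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Imm}{Im}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
\newcommand{\e}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\tm}{\mathfrak t}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\bf A multiscale theorem without smallness and\\
dynamical localization for the quantum kicked rotor\\ at every kick strength}
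\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove dynamical localization for the quantum kicked rotor with a smooth kick of
arbitrary size. For all values of the effective Planck constant outside a set of
Hausdorff dimension zero, the Floquet operator has pure point spectrum and all Sobolev
norms stay bounded in time. For analytic kicks, in particular for $\kappa\cos x$ with
any $\kappa$, the localization is exponential. This extends to every coupling a theorem
of Bourgain on weak kicks. The parameters are only required to provide $L^2$-bounds for
truncated resolvents, and the off-diagonal decay follows from a multiscale induction.
The induction starts from the absence of ballistic transport, which we obtain from the
Wiener--Hopf factorisation of the kick and a subharmonicity argument for determinants.
\end{abstract}

\tableofcontents

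\section{Introduction}

Since the numerical experiments of Casati, Chirikov, Izrailev and Ford \cite{CCIF}, the
kicked rotor has been a basic model of quantum chaos. Its classical counterpart is the
standard map, whose energy is observed to grow diffusively when the kicks are strong. In
the quantum system the growth is observed to stop. Fishman, Grempel and Prange
\cite{FGP} interpreted this as Anderson localization in momentum space, and the effect
was later measured with cold atoms \cite{M}. The corresponding conjecture states that,
for every kick strength and almost every value of the Planck constant, the quasi-energy
spectrum is pure point and the energy is bounded; see \cite{Be} and \cite{B3},
Chapter~16, for mathematical accounts of the problem.

The purpose of this paper is to prove this conjecture. We consider the equation
\begin{equation}\label{rotor}
\ii\partial_t u=\frac{\hbar}{2}(-\ii\partial_x+\beta)^2u+V(x)\sum_{j\in\Z}\delta(t-j)\,u,
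\qquad x\in S^1:=\R/2\pi\Z,
\end{equation}
where $V\in C^\infty(S^1,\R)$, $\hbar\in\R$ is the effective Planck constant and
$\beta\in\R$ is the quasi-momentum. The original model is $V=\kappa\cos x$, $\beta=0$.
We identify $L^2(S^1)$ with $\ell^2(\Z)$ by Fourier series. Then $X:=-\ii\partial_x$ is
the multiplication by $n$, and the evolution over one period is the Floquet operator
\begin{equation}\label{floquet}
\cU:=e^{-\ii\hbar(X+\beta)^2/2}\,e^{-\ii V}.
\end{equation}
We write $A(n,m)$ for the matrix entries of an operator $A$, and we set $\av n:=1+|n|$
and $\|u\|_{H^s}:=\|\av X^su\|$. A real number $\alpha$ is called \emph{Diophantine} if,
for some $\gamma_0>0$ and $\nu\ge1$,
\begin{equation}\label{dioph}
\dist(q\alpha,\Z)\ge\gamma_0\,q^{-\nu},\qquad\forall\,q\ge1 .
\end{equation}

\begin{theorem}\label{main}
Let $V\in C^\infty(S^1,\R)$ be of {\rm any} size and let $\beta\in\R$. There is a set
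$\mathcal E\subset\R$ of Hausdorff dimension zero such that, for all
$\hbar\notin\mathcal E$, the following hold.
\begin{itemize}
\item[(i)] For every $s\ge0$ there is $C_s$ such that
$\sup_{t\in\Z}\|\cU^tu\|_{H^s}\le C_s\|u\|_{H^s}$ for all $u\in H^s$.
\item[(ii)] $L^2(S^1)$ has an orthonormal basis of $C^\infty$ eigenfunctions of $\cU$.
\item[(iii)] If $V$ is real analytic, there are $C,\gamma>0$ such that
$$
\sup_{t\in\Z}|\cU^t(n,m)|\le Ce^{-\gamma|n|}\qquad\text{for }|n|\ge8|m|,
$$
and the Fourier coefficients of each element of the basis in (ii) are
$O(e^{-\gamma|n|})$.
\end{itemize}
If instead one fixes $\hbar$ with $\hbar/4\pi$ Diophantine, then (i)--(iii) hold for all
$\beta$ outside a set of Hausdorff dimension zero.
\end{theorem}

A weaker bound holds under the arithmetic condition alone.

\begin{theorem}\label{growth}
Let $V\in C^\infty(S^1,\R)$ and let $\hbar/4\pi$ be Diophantine. For all $s,\e>0$ there
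is $C$ such that $\|\cU^tu\|_{H^s}\le C\av t^{\e}\|u\|_{H^s}$ for all $\beta\in\R$,
$t\in\Z$ and $u\in H^s$.
\end{theorem}

Both statements are consequences of Theorems \ref{decay} and \ref{loc} on sequence
spaces, which are stated in Section \ref{sec.abstract} once the notation is available.

Some values of $\hbar$ must be excluded. At the quantum resonances, which occur for
rational $\hbar/4\pi$, the energy grows quadratically \cite{IS}. For generic kicks,
Casati and Guarneri \cite{CG} found continuous spectrum also at irrational values which
are very well approximated by rationals. We note that our proof gives no explicit bound
on the localization length $1/\gamma$.

To our knowledge, localization for \eqref{rotor} was previously proved only for weak
kicks. The main result is due to Bourgain \cite{B2}, \cite{B3}. It concerns
$V=\kappa\cos x$ with $\kappa$ small, and parameters of the free evolution outside a set
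of small measure. It builds on the work of Bourgain, Goldstein and Schlag \cite{BGS} on
Schr\"odinger operators with a large potential generated by the skew-shift. In both
papers the size of the coupling is what starts the induction on scales. Non-perturbative
results are known for certain five-diagonal unitary matrices generated by the skew-shift,
see Kr\"uger \cite{K2} and Cedzich--Werner \cite{CW}. They rely on $2\times2$ transfer
matrices, which are not available for \eqref{floquet} because $e^{-\ii V}$ has infinite
range. For potentials which are smooth in time, bounds like the one in Theorem
\ref{growth} were proved by Bourgain \cite{B1} and, on all flat tori, by Berti--Maspero
\cite{BM}. There a transition across a large spectral gap of the Laplacian is unlikely,
whereas a kick contains all the time frequencies with the same amplitude.

Our strategy is borrowed from the work of Berti, Corsi and Procesi \cite{BCP} on
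quasi-periodic solutions of nonlinear PDEs, which develops \cite{B3} and \cite{BB}. Its
principle is that the parameters should only be asked to provide $L^2$-bounds for the
inverses of truncated matrices, since such bounds follow from the variation of the
eigenvalues. The polynomial off-diagonal decay of the inverses is then recovered from
smaller scales, with the help of a covariance property in an auxiliary phase $\theta$.
As in \cite{BCP}, the admissible parameters form an explicit set, see \eqref{cantor},
whose size is estimated independently of the induction. We do not apply the theorems of
\cite{BCP}, which are perturbative.
\\[2mm]
{\it Outline of the ideas.} The restriction of $\cU$ to an interval of $\Z$ depends on
the position of the interval only through two phases $y=(\theta,\xi)\in\T^2$, which move
along an orbit of the skew-shift. We call an interval a \emph{barrier} if its Green
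function is small between the two ends. The proof has four steps.
\begin{enumerate}
\item \emph{There is no ballistic transport.} Let $\Pi_+$ be the projector on the
positive modes. In finite volume, $\det(\Pi_+U^T\Pi_+)$ is a trigonometric polynomial in
$\xi$. Its leading coefficient is the $T$-th power of a number which stays away from
zero, because the Toeplitz operator with symbol $e^{-\ii V}$ is injective. As in Herman's
argument \cite{H}, the mean of $\log|\det|$ is then at least $-CT$. If the asymptotic
velocity were not zero, a number of states proportional to $T$ would leave the half-line
almost completely, and this mean would be much smaller. This is the main new step.
\item \emph{Long intervals are weak barriers for most $y$.} By Guarneri's bound
\cite{G}, step 1 excludes absolutely continuous spectrum. The spectral measures at the two
ends of a long interval are then almost mutually singular.
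\item \emph{Weak barriers produce strong ones.} This is the multiscale induction. As in
Kr\"uger \cite{K1}, Markov's inequality replaces independence. The loss at each step is
controlled by fractional moments, as in \cite{AM}, and does not depend on the initial
scale. Steps 2 and 3 play the role of Kotani's theorem \cite{Ko}.
\item \emph{Barriers occur along every orbit.} The good phases contain squares of
polynomial size, which a Diophantine skew-shift visits in polynomial time. In one
dimension a single barrier separates two sites, a fact also used in \cite{JL}. Hence
$L^2$-bounds imply off-diagonal decay, and the two-box argument of \cite{DK}, \cite{GD}
gives localization.
\end{enumerate}

Step 1 is carried out in Section \ref{sec.ballistic}, and the barriers are constructed
in Section \ref{sec.multi}. The elementary resolvent inequalities are proved in Appendix
\ref{app}. Apart from classical theorems, which are recalled where they are used, all
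proofs are included.

\section{A localization theorem on sequence spaces}

We set $\T:=\R/\Z$, $\ee(z):=e^{2\pi\ii z}$ and $\alpha:=-\hbar/4\pi$. The canonical basis
of $\ell^2(\Z)$ is $(\delta_n)$. The kick $V=\sum_jV_je^{\ii jx}$ acts by the matrix
$(V_{n-m})$. An \emph{interval} is a set $I=(a,b]:=\{n\in\Z: a<n\le b\}$ with integer or
infinite endpoints $a<b$. Its length is $|I|=b-a$, and $\Pi_I$ is the projector on
$\ell^2(I)$.

We use one of the weights
\begin{equation}\label{weights}
\rho(j):=\av j^{-\sigma}\quad(\sigma\ge4),\qquad\text{or}\qquad
\rho(j):=e^{-\mu|j|}\quad(V\text{ analytic}),
\end{equation}
where $\mu>0$ is fixed so small that $\|V\|_\rho:=\sum_j|V_j|\rho(j)^{-2}$ is finite. For
the first weight this sum is always finite. We denote by $\rho_c$ the multiplication by
$\rho(n-c)$. Constants may depend on $V$, $\rho$ and $\alpha$, but never on the intervals
or on the phases.

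\subsection{Unitary truncations and Green functions}

For an interval $I$ and $y=(\theta,\xi)\in\T^2$ we define, on $\ell^2(I)$, the unitary
operators
\begin{equation}\label{trunc}
W_I:=\exp(-\ii\,\Pi_IV\Pi_I),\qquad U_I(y):=\ee(\alpha X^2+\xi X+\theta)\,W_I .
\end{equation}
We omit the index if $I=\Z$, so that $\cU=U(\alpha\beta^2,2\alpha\beta)$. We also write
$\cU_I:=U_I(\alpha\beta^2,2\alpha\beta)$. If $I$ increases to $I_\infty$ then
$W_I\to W_{I_\infty}$ strongly, and hence $U_I^t\to U_{I_\infty}^t$ strongly for each
$t\in\Z$. For all $a\in\Z$ one has the \emph{covariance} property
\begin{equation}\label{cov}
U_{I+a}(y)(n+a,m+a)=U_I(\Phi^ay)(n,m),\qquad
\Phi^a(\theta,\xi):=(\theta+a\xi+a^2\alpha,\ \xi+2a\alpha).
\end{equation}
The skew-shift $\Phi$ preserves the Lebesgue measure of $\T^2$. We denote by $\E$ the
integral with respect to this measure.

\begin{lemma}\label{cut}{\bf (Cutting)}
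There is a sequence $w$ with $\sum_jw(j)\rho(j)^{-2}<\infty$ such that
$|W_I(n,m)|\le w(n-m)$ for all $I$. In particular $\|[X,U_I]\|\le C$. If $I=(a,b]$ and
$a<c<b$, then
\begin{equation}\label{eq.cut}
U_I-U_{(a,c]}\oplus U_{(c,b]}=\rho_c\Gamma\rho_c,\qquad\|\Gamma\|\le e^{\|V\|_\rho}.
\end{equation}
The same holds for complex $\theta$ with $\Imm\theta\ge0$.
\end{lemma}

\begin{proof}
The exponential series writes $W_I(n,m)$ as a sum over paths in $I$ from $m$ to $n$. A
path with steps $j_1,\dots,j_k$ contributes $(-\ii)^kV_{j_1}\cdots V_{j_k}/k!$. Let
$w(n-m)$ be the sum of the moduli of these terms over all paths in $\Z$. Since $1/\rho$
is submultiplicative, $\sum w\rho^{-2}\le e^{\|V\|_\rho}$. Only the paths which visit both
sides of the cut contribute to the left hand side of \eqref{eq.cut}. For these paths
$|n-c|$ and $|m-c|$ are at most $\sum_i|j_i|$, so that
$\rho(n-c)^{-1}\rho(m-c)^{-1}\le\prod_i\rho(j_i)^{-2}$. Hence the entries of $\Gamma$ are
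dominated by a convolution kernel of $\ell^1$-norm at most $e^{\|V\|_\rho}$.
\end{proof}

\begin{defi}{\bf (Transmission)}
For a finite interval $I=(a,b]$ and $c,c'\in\Z$ we set
$$
G_I(y):=(1-U_I(y))^{-1},\qquad
g_I(c,c'):=\max\big\{\|\rho_cG_I\rho_{c'}\|,\ \|\rho_{c'}G_I\rho_c\|\big\}.
$$
The \emph{transmission} of $I$ is $\tm(I)=\tm(I,y):=g_I(a,b)$. These quantities, and
$\|G_I\|$, are $+\infty$ if the inverse does not exist.
\end{defi}

Note that $|G_I(n,m)|\le g_I(n,m)\le\|G_I\|$, and that $\tm(I+a,y)=\tm(I,\Phi^ay)$ by
\eqref{cov}. Let $U_I(0,\xi)=\sum_\vartheta\ee(\vartheta)E_\vartheta$ be the spectral
decomposition, and set
\begin{equation}\label{corr}
Q_I(n,m):=\sum_\vartheta\|E_\vartheta\delta_n\|\,\|E_\vartheta\delta_m\|\le1 .
\end{equation}

\begin{lemma}\label{apriori}{\bf (A priori bounds)}
For every finite $I$, every $\xi\in\T$ and all $R>0$,
\begin{gather}
\meas\{\theta\in\T:\|G_I\|>R\}\le|I|/R,\label{wegner}\\
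\int_\T|G_I(n,m)|^{1/2}d\theta\le C\,Q_I(n,m)^{1/2},\qquad
\int_\T g_I(c,c')^{1/2}d\theta\le C.\label{kolm}
\end{gather}
\end{lemma}

\begin{proof}
We have $G_I=\sum_\vartheta(1-\ee(\theta+\vartheta))^{-1}E_\vartheta$ and
$|1-\ee(z)|\ge4\dist(z,\Z)$ for real $z$. This gives \eqref{wegner}. By the theorem of
Kolmogorov and Smirnov (\cite{D}, Chapter 3), the Cauchy transform $f$ of a complex
measure on the circle with total variation $Q$ satisfies $\int|f|^{1/2}\le CQ^{1/2}$. This
is the first bound in \eqref{kolm}. The second follows because $\sum\rho^{1/2}<\infty$ and
\begin{equation}\label{entries}
g_I(c,c')^{1/2}\le\sum_{n,m\in I}\rho(n-c)^{1/2}\rho(m-c')^{1/2}
\big(|G_I(n,m)|^{1/2}+|G_I(m,n)|^{1/2}\big).
\end{equation}
\end{proof}

The next two lemmas are proved in Appendix \ref{app}. They hold for real $\xi$ and
$\Imm\theta\ge0$.

\begin{lemma}\label{resolvent}{\bf (Barriers)}
Let $I=(a,b]$ be finite, let $Z\subset[a,b]$ be a set of integers containing $a$ and $b$,
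and let $\lambda,R\ge1$. Assume that
\begin{equation}\label{hypZ}
\|G_J\|\le R,\quad g_J(c,c')\le\lambda\qquad
\text{for all $J$ with endpoints in $Z$ and all }c,c'\in Z.
\end{equation}
\begin{itemize}
\item[(i)] If $c\le p<q\le c'$ belong to $Z$, then
$g_I(c,c')\le C\lambda^2\big(\tm((p,q])+R\rho(q-p)\big)$.
\item[(ii)] Let $c\in Z\setminus\{a,b\}$, $I_1:=(a,c]$, $I_2:=(c,b]$ and
$\eta\ge R\rho(\min\{|I_1|,|I_2|\})$. Then
$$
\tm(I)\le\eta+C\lambda\,(\tm(I_1)+\eta)(\tm(I_2)+\eta).
$$
\end{itemize}
\end{lemma}

\begin{lemma}\label{product}{\bf (Exponential weights)}
Let $\rho(j)=e^{-\mu|j|}$ and $\tilde\tm(I):=\tm(I)+e^{-\mu|I|}$. If a finite interval
$I$ is cut at $c$ into $I_1$ and $I_2$, then
$$
\tilde\tm(I)\le C\,(1+g_I(c,c))(1+g_{I_1}(c,c))(1+g_{I_2}(c,c))\;
\tilde\tm(I_1)\,\tilde\tm(I_2).
$$
\end{lemma}

\subsection{Main abstract results}\label{sec.abstract}

\begin{defi}{\bf (Non-resonant intervals)}
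Let $R\ge1$. A finite interval $I$ is \emph{$(y,R)$-non-resonant} if $\|G_J(y)\|\le R$ for
all intervals $J\subseteq I$.
\end{defi}

The central result says that these $L^2$-bounds imply off-diagonal decay, for all phases.

\begin{theorem}\label{decay}{\bf (Off-diagonal decay)}
Let $\alpha$ be Diophantine. In (i) and (ii), $I=(a,b]$ is any $(y,R)$-non-resonant
interval, $a\le c<c'\le b$, and $N:=c'-c$.
\begin{itemize}
\item[(i)] For every $A>0$ there are $\sigma$ and $C$ such that, with
$\rho(j)=\av j^{-\sigma}$,
$$
g_I(c,c')\le CR^3N^{-A}\qquad\text{whenever $\xi$ is real and }0\le\Imm\theta\le1/N .
$$
\item[(ii)] Let $V$ be analytic and $\rho(j)=e^{-\mu|j|}$. There is $\gamma>0$ and, for
every $\tau>0$, a number $N_\tau$ such that
$$
g_I(c,c')\le e^{-\gamma N}\qquad\text{whenever $y$ is real, $N\ge N_\tau$ and }R\le N^\tau.
$$
\end{itemize}
\end{theorem}

The proof occupies Sections \ref{sec.ballistic} and \ref{sec.multi}. We now describe the
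admissible parameters. Let $\mathcal G_{N,\tau}$ be the set of $(\alpha,\beta)\in\R^2$ such
that
\begin{equation}\label{nonres}
\dist(\spec\cU_J,\spec\cU_{J'})\ge2N^{-\tau}
\end{equation}
for all intervals $J\subset\{|n|\le N/4\}$ and $J'\subset\{N/2\le|n|\le2N\}$. We define
\begin{equation}\label{cantor}
\mathcal C:=\{(\alpha,\beta):\alpha\text{ is Diophantine}\}\ \cap\
\bigcup_{\tau,N_0\ge1}\ \bigcap_{N\ge N_0}\mathcal G_{N,\tau}.
\end{equation}

\begin{theorem}\label{loc}{\bf (Localization)}
If $(\alpha,\beta)\in\mathcal C$ then, for every $A>0$,
\begin{equation}\label{eq.loc}
\sup_{t\in\Z}|\cU^t(n,m)|\le C_A\av n^{-A}\qquad\text{for }|n|\ge8|m|.
\end{equation}
If $V$ is analytic, the right hand side can be replaced by $Ce^{-\gamma|n|}$ for some
$\gamma>0$. Here the constants may also depend on $\beta$.
\end{theorem}

\begin{proof}
Let $\tau,N_0$ be as in \eqref{cantor}. Since $|\cU^t(n,m)|\le1$, we may assume that
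$N:=|n|$ is large. Set $h:=\lfloor N/8\rfloor$ and $I_k:=(k-h,k+h]$. Then
$I_m\subset\{|\cdot|\le N/4\}$ and $I_n\subset\{N/2\le|\cdot|\le2N\}$.

Let $\Lambda\supset[-3N,3N]$ be a finite interval, and let $\psi$ be an eigenvector of
$\cU_\Lambda$ with eigenvalue $\ee(\vartheta)$. For
$y:=(\alpha\beta^2-\vartheta,2\alpha\beta)$ we have $U_\Lambda(y)\psi=\psi$ and
$\|G_J(y)\|^{-1}=\dist(\ee(\vartheta),\spec\cU_J)$. By \eqref{nonres}, at least one of
$I_m$, $I_n$ is $(y,N^\tau)$-non-resonant. Call it $I=I_k=(a,b]$. Applying \eqref{eq.cut}
at $a$ and then at $b$, we get
$$
\Pi_I\psi=G_I\Pi_I(\rho_a\Gamma\rho_a+\rho_b\Gamma'\rho_b)\psi .
$$
Put $\Psi:=\|\av X^{-1}\psi\|$. The numbers $\|\rho_a\psi\|$, $\|\rho_b\psi\|$,
$|\psi(n)|$ and $|\psi(m)|$ are at most $CN\Psi$. By Theorem \ref{decay}(i),
$$
|\psi(k)|\le CN\big(g_I(a,k)+g_I(k,b)\big)\Psi\le CN^{1+3\tau-A}\Psi .
$$
Whether $k=m$ or $k=n$, it follows that $|\psi(n)\psi(m)|\le CN^{2+3\tau-A}\Psi^2$.

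We sum this bound over an orthonormal basis of eigenvectors. The sum of the numbers
$\Psi^2$ is $\sum_{j\in\Lambda}\av j^{-2}\le C$. Thus
$|\cU_\Lambda^t(n,m)|\le CN^{2+3\tau-A}$, uniformly in $t$ and $\Lambda$. Letting
$\Lambda\uparrow\Z$ at fixed $t$ gives \eqref{eq.loc}, since $A$ is arbitrary. In the
analytic case we use Theorem \ref{decay}(ii) instead, noting that $N^\tau\le h^{2\tau}$.
\end{proof}

\section{Application to the kicked rotor}

\subsection{Variation of the eigenvalues}

\begin{lemma}\label{variation}
Fix $\beta$ and let $\alpha$ vary in a compact interval, or fix $\alpha\ne0$ and let
$\beta$ vary in a compact interval. For $N$ large and $\tau\ge1$, the values of the varying
parameter for which $(\alpha,\beta)\notin\mathcal G_{N,\tau}$ are covered by $CN^8$ real
intervals of length at most $N^{-\tau}$.
\end{lemma}

\begin{proof}
The matrix $\cU_J=\ee(\alpha(X+\beta)^2)W_J$ is unitary and analytic in the parameter. By
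Rellich's theorem for normal matrices (\cite{Ka}, Chapter II), its eigenvalues
$\ee(\vartheta)$ and unit eigenvectors $\psi$ can be chosen analytic. Then
\begin{equation}\label{hellmann}
\partial_\alpha\vartheta=\av{\psi,(X+\beta)^2\psi},\qquad\text{respectively}\qquad
\partial_\beta\vartheta=2\alpha\av{\psi,(X+\beta)\psi}.
\end{equation}
Let $\vartheta$, $\vartheta'$ correspond to intervals $J$, $J'$ as in \eqref{nonres}. For
$N$ large,
$$
N^2/8\le\partial_\alpha(\vartheta'-\vartheta)\le5N^2,\qquad\text{respectively}\qquad
|\alpha|N/2\le|\partial_\beta(\vartheta'-\vartheta)|\le5|\alpha|N .
$$
If $|\ee(\vartheta)-\ee(\vartheta')|<2N^{-\tau}$ then
$\dist(\vartheta'-\vartheta,\Z)<N^{-\tau}/2$. This happens on at most $CN^2$ intervals of
length at most $N^{-\tau}$. Finally, there are at most $CN^4$ pairs $(J,J')$, and at most
$CN^2$ pairs of eigenvalues for each of them.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

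By Lemma \ref{variation}, the parameters which lie outside $\mathcal G_{N,\tau}$ for
infinitely many $N$ form a set of Hausdorff dimension at most $9/\tau$. Those for which
this happens for every $\tau$ form a set of dimension zero. The rational and the Liouville
numbers also form a set of dimension zero. So it is enough to prove (i)--(iii) for
$(\alpha,\beta)\in\mathcal C$.

Let $s>0$, and let $\Delta_j$ be the projector on $\{2^j\le\av n<2^{j+1}\}$. We always
have $\|\Delta_j\cU^t\Delta_k\|\le1$. For $j\ge k+5$, \eqref{eq.loc} gives
$\|\Delta_j\cU^t\Delta_k\|\le C2^{-(s+1)j}$. Therefore
$$
2^{s(j-k)}\|\Delta_j\cU^t\Delta_k\|\le C2^{-\min(s,1)|j-k|}\qquad\forall\,j,k\ge0,\ t\in\Z,
$$
and (i) follows from Schur's test.

By (i), the orbit of each $u\in H^1$ is relatively compact in $L^2$. By the RAGE theorem,
a vector with relatively compact orbit lies in the pure point subspace. Hence $\cU$ has
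pure point spectrum. The projector $E_\vartheta$ on an eigenspace of $\cU$ is the strong
limit of $T^{-1}\sum_{t<T}\ee(-t\vartheta)\cU^t$, so its entries obey the bounds of Theorem
\ref{loc}. Applying the Gram--Schmidt procedure to the vectors $E_\vartheta\delta_m$,
$m\in\Z$, we obtain (ii) and (iii). \qed

\begin{rmk}
The quantisation of the standard map with parameter $K$ has the kick
$\hbar^{-1}K\cos x$. Theorem \ref{main} also holds with $V$ replaced by $V/\hbar$. Indeed
Theorem \ref{loc} is applied at fixed $\hbar$, and on compact intervals not containing $0$
the first derivative in \eqref{hellmann} changes only by $O(1)$.
\end{rmk}

\subsection{Proof of Theorem \ref{growth}}

Let $t\ge1$, $N:=|n-m|\ge1$ and $\eta:=1/(t+N)$. If $\Imm\theta=\eta$ then
$\|G_J\|\le(1-e^{-2\pi\eta})^{-1}\le t+N$ for every finite $J$. For a finite interval
$\Lambda$ containing $n$ and $m$, the Neumann series gives
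$$
U_\Lambda(0,\xi)^t=\int_0^1\ee(-t(z+\ii\eta))\,G_\Lambda(z+\ii\eta,\xi)\,dz .
$$
We apply Theorem \ref{decay}(i) and let $\Lambda\uparrow\Z$. This yields
$|\cU^t(n,m)|\le C_A(t+N)^3N^{-A}$ for every $A$. The same bound holds for the adjoint
$\cU^{-t}$. Hence $\|\cU^t\|_{H^r\to H^r}\le C_r\av t^3$ for \emph{every} $r\ge0$. As in
\cite{B1}, interpolation with the $L^2$-norm gives
$\|\cU^t\|_{H^s\to H^s}\le C\av t^{3s/r}$ for $r\ge s$, and we take $r$ large. \qed

\section{Absence of ballistic transport}\label{sec.ballistic}

In this section $\alpha$ is any real number.

\begin{theorem}\label{ballistic}{\bf (Zero velocity)}
One has $T^{-2}\,\E\|XU^T\delta_0\|^2\to0$ as $T\to\infty$.
\end{theorem}

\subsection{A lower bound for determinants}

Let $\Pi_+:=\Pi_{(0,\infty)}$, $\Pi_-:=1-\Pi_+$, $\Lambda:=(-L,L]$ and $\Lambda_+:=(0,L]$.
For a matrix $A$ on $\Lambda$, we denote by $A[S,S']$ the submatrix with rows in $S$ and
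columns in $S'$. We set $\det_+A:=\det A[\Lambda_+,\Lambda_+]$.

\begin{lemma}\label{herman}
There is $C_V$ such that, for all large $L$ and all $T\ge1$,
$$
\E\log|{\det}_+U_\Lambda^T|\ \ge\ T\log|{\det}_+W_\Lambda|\ \ge\ -C_VT .
$$
\end{lemma}

\begin{proof}
By the Cauchy--Binet formula,
$$
{\det}_+U_\Lambda(y)^T=\ee(TL\theta)\sum_{S_1,\dots,S_{T-1}}\ \prod_{t=1}^T
\ee\Big(\xi\sum_{n\in S_t}n\Big)\det U_\Lambda(0,0)[S_t,S_{t-1}],
$$
where $S_0=S_T=\Lambda_+$ and the other $S_t$ run over the subsets of $\Lambda$ with $L$
elements. Among these subsets, $\Lambda_+$ is the only one which maximises
$\sum_{n\in S}n$. So the right hand side is a trigonometric polynomial in $\xi$ whose
highest frequency comes from a single term, of modulus $|\det_+W_\Lambda|^T$. By Jensen's
formula, the mean of the logarithm of its modulus is at least the logarithm of this number.
This is the first inequality.

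Since $W_\Lambda$ is unitary,
$|\det_+W_\Lambda|^2=\det(1-\mathcal H_L^*\mathcal H_L)$, where
$\mathcal H_L:=\Pi_-W_\Lambda\Pi_+$. The entries of $\mathcal H_L$ converge to those of
$\mathcal H:=\Pi_-W\Pi_+$. They are dominated by $w(n-m)$, which is square summable over
$n\le0<m$. Hence $\mathcal H_L\to\mathcal H$ in Hilbert--Schmidt norm, and
$$
|{\det}_+W_\Lambda|^2\to\det(1-\mathcal H^*\mathcal H)\qquad\text{as }L\to\infty .
$$
It remains to show that this Fredholm determinant is not zero. Otherwise there is
$f=\Pi_+f\ne0$ with $\|\mathcal Hf\|=\|f\|$, that is, $Wf=\Pi_-Wf$. Write $V=V^++V^-$ with
$V^+:=\sum_{j\ge0}V_je^{\ii jx}$. Multiplication by $e^{-\ii V^+}$ preserves the range of
$\Pi_+$, and multiplication by $e^{\ii V^-}$ preserves the range of $\Pi_-$. Thus
$e^{-\ii V^+}f=e^{\ii V^-}Wf$ lies in both ranges. This forces $f=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{ballistic}}

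{\it The averaged velocity.} Call a bounded measurable family of operators $A(y)$ on
$\ell^2(\Z)$ \emph{covariant} if $A(y)(n+a,m+a)=A(\Phi^ay)(n,m)$ for all $a,n,m$. Covariant
families form a $*$-algebra which contains $U$. Since $\Phi$ preserves the measure,
$$
\E\,(AB)(0,0)=\sum_n\E\,A(0,n)B(n,0)=\sum_n\E\,A(-n,0)B(0,-n)=\E\,(BA)(0,0).
$$
Hence the map $A\mapsto U^{-1}AU$ preserves $\E A(0,0)$ and the Hilbertian norm
$\|A\|_2:=(\E\|A\delta_0\|^2)^{1/2}$. On $H^1$ we have $U^{-1}XU=X-V'$, and therefore
\begin{equation}\label{velocity}
U^{-T}XU^T=X+Tv_T,\qquad v_T:=-\frac1T\sum_{t=0}^{T-1}U^{-t}V'U^t .
\end{equation}
The family $v_T$ is covariant and self-adjoint. It satisfies $\|v_T\|\le M:=\sup|V'|$ and
$\E v_T(0,0)=0$. By von Neumann's mean ergodic theorem, $(v_T)$ is a Cauchy sequence for
$\|\cdot\|_2$. Since $T^{-2}\E\|XU^T\delta_0\|^2=\|v_T\|_2^2$, we have to show that
$v_\infty:=\lim\|v_T\|_2$ vanishes. Assume that $v_\infty>0$ and set
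$c_1:=v_\infty^2/(8M)$. Below, $\e>0$ is small in terms of $v_\infty$, $M$ and $C_V$.

\smallskip
\noindent{\it States with a definite velocity.} If $A$ is covariant and $J$ is an interval
of length $\ell$, then
$$
\ell^{-1}\,\E\|(1-\Pi_J)A\Pi_J\|_{HS}^2=\sum_n\min(1,|n|/\ell)\,\E|A(n,0)|^2 .
$$
This is at most $\|A\|_2^2$, and it tends to $0$ as $\ell\to\infty$. Choose $T_0$ such that
$\|v_T-v_{T_0}\|_2\le\e/2$ for all $T\ge T_0$. Applying these two facts to $v_T-v_{T_0}$ and
to $v_{T_0}$, we find $\ell$ such that
\begin{equation}\label{offblock}
\E\|(1-\Pi_J)v_T\Pi_J\|_{HS}^2\le\e^2\ell\qquad\text{for all $T\ge T_0$ and }|J|=\ell .
\end{equation}
Let $\phi_1,\dots,\phi_\ell\in\ell^2(J)$ be an orthonormal basis of eigenvectors of
$\Pi_Jv_T\Pi_J$, chosen measurably in $y$, with eigenvalues $u_i$. Set
$r_i:=\|(v_T-u_i)\phi_i\|=\|(1-\Pi_J)v_T\phi_i\|$. We regard $u$ and $r$ as random variables
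on $\T^2\times\{1,\dots,\ell\}$ with the uniform probability $\mathbb P$, and we denote their
means by a bar. For $T$ large,
$$
|u|\le M,\qquad\overline u=0,\qquad\overline{r^2}\le\e^2,\qquad
\overline{u^2}=\|v_T\|_2^2-\overline{r^2}\ge v_\infty^2/2 .
$$
The negative part of $u$ has mean $\overline{|u|}/2\ge v_\infty^2/(4M)=2c_1$. Hence
$\mathbb P(u\le-c_1)\ge c_1/M$. Moreover $\mathbb P(r>\sqrt\e)\le\e$. We call $\phi_i$
\emph{outgoing} if $u_i\le-c_1$ and $r_i\le\sqrt\e$. This event has probability at least
$c_1/(2M)$.

\smallskip
\noindent{\it Conclusion.} We place $\lfloor c_1T/(2\ell)\rfloor$ disjoint intervals $J$ of
length $\ell$ in $(0,c_1T/2]$. Let $\mathcal N(y)$ be the total number of their outgoing
vectors. These vectors are orthonormal, and $\E\mathcal N\ge c_1^2T/(8M)$ for $T$ large.

Let $\phi_i\in\ell^2(J)$ be outgoing and let $n_0\in J$. By \eqref{velocity},
$$
\|(X-n_0-Tu_i)U^T\phi_i\|=\|(X-n_0)\phi_i+T(v_T-u_i)\phi_i\|\le\ell+T\sqrt\e .
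$$
Since $n_0+Tu_i\le-c_1T/2$, we deduce that $\|\Pi_+U^T\phi_i\|\le4\sqrt\e/c_1$ as soon as
$T\ge\ell/\sqrt\e$.

Fix such a large $T$ and let $L\to\infty$. Complete the outgoing vectors to an orthonormal
basis of $\ell^2(\Lambda_+)$. By Hadamard's inequality, $|\det_+U_\Lambda^T|$ is at most the
product of the norms $\|\Pi_+U_\Lambda^T\phi\|\le1$ over this basis. Since $U_\Lambda^T\to U^T$
strongly,
$$
\limsup_{L\to\infty}\ \log|{\det}_+U_\Lambda(y)^T|\le\mathcal N(y)\log(4\sqrt\e/c_1).
$$
The functions on the left are non-positive. So Fatou's lemma and Lemma \ref{herman} give
$$
-C_VT\le\frac{c_1^2T}{8M}\log(4\sqrt\e/c_1).
$$
This is false for $\e$ small. Hence $v_\infty=0$. \qed

\subsection{Singular spectrum}

\begin{coro}\label{singular}
For almost every $\xi$, the operator $U_{(0,\infty)}(0,\xi)$ has no absolutely continuous
spectrum.
\end{coro}

\begin{proof}
By \eqref{eq.cut}, $U-U_{(-\infty,0]}\oplus U_{(0,\infty)}$ is trace class. Two unitary
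operators which differ by a trace class operator have unitarily equivalent absolutely
continuous parts \cite{BK}. So it is enough to consider $U=U(0,\xi)$, for which we follow
\cite{G}.

Set $Y_{T,m}(\xi):=T^{-2}\sum_{t=1}^T\|(X-m)U^t\delta_m\|$. By Theorem \ref{ballistic} and
\eqref{cov}, $\E Y_{T,m}\to0$. By Fatou's lemma, for almost every $\xi$ we have
$\liminf_TY_{T,m}=0$ for all $m$. Fix such a $\xi$ and suppose that $U$ has absolutely
continuous spectrum. Then there are $m$ and a spectral projector $E$ of $U$ such that
$\phi:=E\delta_m$ is not zero and its spectral measure has a density bounded by some $D$. By
Parseval's identity, $\sum_t|\av{\delta_n,U^t\phi}|^2\le D$ for every $n$. If $\Pi$ is the
projector on $\{|n-m|\le\e T\}$, then
$$
\|\phi\|^2=\av{U^t\phi,U^t\delta_m}\le\|\Pi U^t\phi\|+(\e T)^{-1}\|(X-m)U^t\delta_m\| .
$$
Averaging over $1\le t\le T$ gives $\|\phi\|^2\le(D(2\e+1/T))^{1/2}+Y_{T,m}/\e$. We take the
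lower limit as $T\to\infty$ and then let $\e\to0$. This gives $\phi=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{decay}}\label{sec.multi}

We write $\tm_L(y):=\tm((0,L],y)$. The Diophantine condition is not used before Section
\ref{sec.sep}.

\subsection{Initialisation}

\begin{lemma}\label{init}
For each of the weights \eqref{weights}, $\E\,\tm_L^{1/2}\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Let $I:=(0,L]$. By \eqref{entries}, \eqref{kolm} and dominated convergence, it is enough to
prove that $\int_\T Q_I(n,m)\,d\xi\to0$ when $n\ge1$ and $L-m\ge0$ are fixed. For $k\in I$ we
define a probability measure $\omega_{L,k}$ on $\T^2$ by
$$
\int f\,d\omega_{L,k}:=\int_\T\sum_\vartheta f(\vartheta,\xi)\,\|E_\vartheta\delta_k\|^2\,d\xi,
$$
with $E_\vartheta$ as in \eqref{corr}. Its Fourier coefficients are
\begin{equation}\label{fourier}
\int_\T\ee(j\xi)\,U_I(0,\xi)^t(k,k)\,d\xi,\qquad t,j\in\Z .
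\end{equation}

For $k=n$ these coefficients converge to those built in the same way from $U_{(0,\infty)}$.
So $\omega_{L,n}$ converges weakly to $\omega:=\omega_\xi(d\vartheta)\,d\xi$, where
$\omega_\xi$ is the spectral measure of $\delta_n$ for $U_{(0,\infty)}(0,\xi)$. By Corollary
\ref{singular}, almost every $\omega_\xi$ is singular. Hence $\omega$ is singular on $\T^2$.

For $k=m$ and $t\ge1$, set $h(\xi):=\ee(-tm\xi)U_I(0,\xi)^t(m,m)$. Since
$\|[X,U_I]\|\le C$,
$$
|h'(\xi)|\le2\pi\sum_{t'=1}^t\|(X-m)U_I^{t'}\delta_m\|\le Ct^2 .
$$
An integration by parts bounds \eqref{fourier} by $Ct^2/|j+tm|$, which tends to $0$ because
$m\to\infty$. Negative $t$ are obtained by conjugation, and $t=0$ is trivial. So
$\omega_{L,m}$ converges weakly to the Lebesgue measure.

Given $\e>0$, choose a continuous $f:\T^2\to[0,1]$ with $\E f\le\e$ and
$\int(1-f)\,d\omega\le\e$. We insert $1=(1-f)+f$ in \eqref{corr}. The Cauchy--Schwarz
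inequality gives
$$
\int_\T Q_I(n,m)\,d\xi\le\Big(\int(1-f)\,d\omega_{L,n}\Big)^{1/2}
+\Big(\int f\,d\omega_{L,m}\Big)^{1/2},
$$
and the upper limit of the right hand side is at most $2\sqrt\e$.
\end{proof}

\subsection{Inductive step}

Lemma \ref{init} gives no rate of convergence. For this reason the losses in the next proof
must depend only on the ratio of two consecutive scales.

\begin{prop}\label{multiscale}{\bf (Multiscale)}
Let $\rho(j)=\av j^{-\sigma}$ with $\sigma\ge300$. There is an increasing sequence of
integers $L_k$, with $L_{k+1}\le L_k^2$, such that for all large $k$
$$
\meas\{y\in\T^2:\tm_{L_k}(y)\le L_k^{-\sigma/8}\}\ge1/2 .
$$
\end{prop}

\begin{proof}
We shall choose first a large integer $m_0$ and then $L_0\ge m_0$. Define
$$
m_{k+1}:=\lfloor m_k^{3/2}\rfloor,\qquad L_{k+1}:=m_kL_k .
$$
By induction $m_k\le L_k\le L_0m_k^3$, and so $L_{k+1}\le L_k^2$. An interval of length $L_k$
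is \emph{good} if its transmission is at most $m_k^{-\sigma/2}$, and \emph{bad} otherwise.
Let $P_k$ be the measure of the set of $y$ for which it is bad. By \eqref{cov}, $P_k$ does
not depend on the position of the interval. We claim that
\begin{equation}\label{recursion}
P_{k+1}\le P_k+C/m_k,
\end{equation}
with $C$ independent of $k$, $m_0$ and $L_0$.

Write $m=m_k$ and $L=L_k$, and set
$$
I:=(0,mL],\qquad Z:=\{0,L,\dots,mL\},\qquad R:=m^4L,\qquad\lambda:=m^{10}.
$$
There are at most $m^2$ intervals with endpoints in $Z$. By Lemma \ref{apriori}, condition
\eqref{hypZ} fails on a set of measure at most
$$
m^2\cdot mL/R+Cm^4\lambda^{-1/2}\le C/m .
$$
The points of $Z$ divide $I$ into $m$ intervals of length $L$. By Markov's inequality, the set
where at least $m-1$ of them are bad has measure at most $mP_k/(m-1)\le P_k+2/m$.

Let $y$ be outside these two sets. Then two of the $m$ intervals are good. We cut $I$ at a
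point of $Z$ into $I_1$ and $I_2$, each containing a good interval. Moreover
$$
\eta:=R\rho(L)\le m^4L^{1-\sigma}\le m^{5-\sigma}\le m^{-\sigma/2}.
$$
Lemma \ref{resolvent}(i) gives $\tm(I_1),\tm(I_2)\le C\lambda^2m^{-\sigma/2}$. Then Lemma
\ref{resolvent}(ii) gives, for $m_0$ large,
$$
\tm(I)\le m^{5-\sigma}+C\lambda^5m^{-\sigma}\le C'm^{50-\sigma}\le m^{-3\sigma/4}
\le m_{k+1}^{-\sigma/2}.
$$
So $I$ is good, and \eqref{recursion} is proved.

We now fix $m_0$ so large that also $\sum_kC/m_k\le1/4$. By Lemma \ref{init}, we can then
choose $L_0$ such that $P_0\le1/4$. It follows that $P_k\le1/2$ for all $k$. For $k$ large we
have $L_k\le m_k^4$, and hence $m_k^{-\sigma/2}\le L_k^{-\sigma/8}$.
\end{proof}

\subsection{Separation properties}\label{sec.sep}

We now pass from a positive fraction of the phases to all of them. From now on $\alpha$ is
Diophantine. We need two standard facts.

\begin{lemma}\label{weyl}{\bf (Equidistribution)}
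There is $\delta_*=\delta_*(\alpha)\in(0,1)$ such that, for every $y\in\T^2$, every interval
$I$ of length $N$ and every square $\mathcal S\subset\T^2$ with sides parallel to the axes,
$$
\big|\#\{a\in I:\Phi^ay\in\mathcal S\}-N\meas\mathcal S\big|\le CN^{1-\delta_*}.
$$
\end{lemma}

\begin{proof}
Let $H:=\lfloor N^{1/(3\nu+2)}\rfloor$, with $\nu$ as in \eqref{dioph}. For $h\in\Z^2$ with
$0<|h|_\infty\le H$, set $\Sigma_h:=\sum_{a\in I}\ee(h\cdot\Phi^ay)$. If $h_1=0$ this is a
geometric sum, and $|\Sigma_h|\le CH^\nu$. If $h_1\ne0$ we use van der Corput's inequality
with $H^2$ shifts. It produces geometric sums with ratios $\ee(2h_1j\alpha)$,
$1\le j\le H^2$, and gives $|\Sigma_h|^2\le C(N^2H^{-2}+NH^{3\nu})$. In both cases
$|\Sigma_h|\le CN/H$. By the Erd\H os--Tur\'an--Koksma inequality \cite{DT}, the quantity to
be estimated is at most $C(N/H+\log^2(2H)\max_h|\Sigma_h|)$. So we can take
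$\delta_*=1/(6\nu+4)$.
\end{proof}

\begin{lemma}\label{smallness}{\bf (Propagation of smallness)}
There is an absolute constant $c_0\in(0,1)$ such that every subharmonic function $f\le0$ on
$\{|z|<2\}$ satisfies $f(z)\le c_0\int_{-1/2}^{1/2}f(x)\,dx$ for all $|z|\le1$.
\end{lemma}

\begin{proof}
We may assume $f\not\equiv-\infty$. By the Riesz representation, $-f$ is the sum of a
non-negative harmonic function and of the integral, against a positive measure in $\zeta$, of
$k(z,\zeta):=\log|(4-\bar\zeta z)/(2(z-\zeta))|$. For the first term we use Harnack's
inequality. For the second we use $k(z,\zeta)\ge c(2-|\zeta|)$ for $|z|\le1$, together with
$\int_{-1/2}^{1/2}k(x,\zeta)\,dx\le C(2-|\zeta|)$.
\end{proof}

Set $c_*:=c_0^2/4$ and $C_0:=9/\delta_*$. These numbers do not depend on the weight.

\begin{prop}\label{separation}{\bf (Separation by barriers)}
Let $\mathfrak p,\e\in(0,1)$, and let $L$ be large in terms of $\mathfrak p$ and $\alpha$.
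Assume that $\meas\{\tm_L\le\e\}\ge\mathfrak p$. Then, for all real $\xi$ and all $\theta$ with
$0\le\Imm\theta\le L^{-4}/2$, every interval of length $N\ge L^{C_0}$ contains at least
$\mathfrak pN/(4L)$ disjoint intervals $J$ of length $L$ such that
$$
\tm(J,y)\le2L^2\e^{c_*\mathfrak p}.
$$
\end{prop}

\begin{proof}
By \eqref{wegner}, the set $\mathcal A:=\{y\in\T^2:\tm_L\le\e,\ \|G_{(0,L]}\|\le L^2\}$ has
measure at least $3\mathfrak p/4$. Divide $\T^2$ into $L^8$ squares of side $r:=L^{-4}$. Let
$\mathcal B$ be the union of the squares in which $\mathcal A$ has density at least
$\mathfrak p/4$. Then $\meas\mathcal B\ge\mathfrak p/2$.

Let $\mathcal S$ be one of the squares of $\mathcal B$, and pick $y_1\in\mathcal S\cap\mathcal A$.
On the complex bidisc of radius $2r$ with the same centre as $\mathcal S$ we have
$$
\|U_{(0,L]}(y)-U_{(0,L]}(y_1)\|\le CLr\le L^{-2}/2 .
$$
So $G_{(0,L]}$ is holomorphic on this bidisc, with norm at most $2L^2$. The function
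$f:=\log(\tm_L/(2L^2))$ is therefore non-positive there, and it is subharmonic in each
variable. Its mean over $\mathcal S$ is at most $(\mathfrak p/4)\log\e$. We apply Lemma
\ref{smallness} in $\theta$ and then in $\xi$. This gives $f\le c_*\mathfrak p\log\e$ on the
concentric bidisc of radius $r$. Consequently
\begin{equation}\label{onB}
\tm_L(\theta,\xi)\le2L^2\e^{c_*\mathfrak p}\qquad
\text{if }(\mathrm{Re}\,\theta,\xi)\in\mathcal B\text{ and }0\le\Imm\theta\le r/2 .
\end{equation}

Let $|I|=N\ge L^{C_0}$. By Lemma \ref{weyl}, the number of $a\in I$ with
$\Phi^a(\mathrm{Re}\,\theta,\xi)\in\mathcal B$ is at least
$$
\mathfrak pN/2-CL^8N^{1-\delta_*}\ge\mathfrak pN/2-CN/L .
$$
For $L$ large, at least $\mathfrak pN/4$ of these points satisfy $(a,a+L]\subset I$. Selecting
them from left to right, we find at least $\mathfrak pN/(4L)$ with mutual distances at least
$L$. Since $\Phi^a$ does not change $\Imm\theta$, \eqref{cov} and \eqref{onB} show that the
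intervals $(a,a+L]$ have the required property.
\end{proof}

\noindent{\it Proof of Theorem \ref{decay}(i).}
Fix $\sigma\ge300$ so large that $c_*\sigma/16-2\ge2C_0A$, and let $(L_k)$ be given by
Proposition \ref{multiscale}. Since $g_I(c,c')\le R$, we may assume that $N$ is large. Let
$L=L_k$ be the largest scale with $L^{C_0}\le N$. Then $N<L^{2C_0}$ and
$\Imm\theta\le1/N\le L^{-4}/2$.

We apply Proposition \ref{separation} with $\mathfrak p=1/2$ and $\e=L^{-\sigma/8}$. It gives
an interval $(p,p+L]\subset(c,c']$ with transmission at most $2L^{2-c_*\sigma/16}$. Since $I$
is non-resonant, \eqref{hypZ} holds with $\lambda=R$ and $Z=[a,b]\cap\Z$. By Lemma
\ref{resolvent}(i),
$$
g_I(c,c')\le CR^2\big(2L^{2-c_*\sigma/16}+RL^{-\sigma}\big)\le C'R^3L^{-2C_0A}\le C'R^3N^{-A},
$$
as claimed. \qed

\subsection{Analytic kicks}

It remains to prove Theorem \ref{decay}(ii). Let $\rho(j)=e^{-\mu|j|}$, and set
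$a_L:=\E\log\tilde\tm((0,L])$. By Lemma \ref{product}, \eqref{kolm} and \eqref{cov},
$$
a_{L+L'}\le a_L+a_{L'}+C_1
$$
for some constant $C_1$. By Jensen's inequality and Lemma \ref{init}, $a_L\to-\infty$. So the
subadditive sequence $a_L+C_1$ takes a negative value. By Fekete's lemma there is
$\gamma_1\in(0,\mu)$ such that $a_L\le-2\gamma_1L$ for all large $L$. Since
$\log\tilde\tm((0,L])\ge-\mu L$ everywhere, we deduce
$$
\meas\{\tm_L\le e^{-\gamma_1L}\}\ge\mathfrak p:=\gamma_1/\mu .
$$

Take $L:=\lfloor N^{1/C_0}\rfloor$ with $N$ large. By Proposition \ref{separation}, the
interval $(c,c']$ contains $k\ge\mathfrak pN/(4L)$ disjoint intervals $J$ of length $L$ with
$$
\tilde\tm(J)\le2L^2e^{-c_*\mathfrak p\gamma_1L}+e^{-\mu L}\le e^{-\gamma_2L},
\qquad\gamma_2:=c_*\mathfrak p\gamma_1/2 .
$$
Their complement in $(c,c']$ consists of at most $k+1$ intervals, each with
$\tilde\tm\le2R$. We apply Lemma \ref{product} at most $2k$ times and obtain
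$$
\tilde\tm((c,c'])\le(CR^3)^{2k}(2R)^{k+1}e^{-\gamma_2Lk}\le\big(C'R^8e^{-\gamma_2L}\big)^k .
$$
If $R\le N^\tau$ and $N$ is large in terms of $\tau$, the last expression is at most
$e^{-\gamma_2Lk/2}\le e^{-\gamma_2\mathfrak pN/8}$. Finally, Lemma \ref{resolvent}(i) with
$(p,q]=(c,c']$ gives
$$
g_I(c,c')\le CR^2\big(e^{-\gamma_2\mathfrak pN/8}+Re^{-\mu N}\big)\le e^{-\gamma N},
\qquad\gamma:=\gamma_2\mathfrak p/16,
$$
for $N\ge N_\tau$. This completes the proof of Theorem \ref{decay}. \qed

\appendix
\section{Proof of Lemmas \ref{resolvent} and \ref{product}}\label{app}

Suppose that $I=(a,b]$ is cut at $p$. Set $G':=G_{(a,p]}\oplus G_{(p,b]}$, and let
$B:=\rho_p\Gamma\rho_p$ be the operator in \eqref{eq.cut}. Then
\begin{equation}\label{resid}
G_I=G'+G_IBG'=G'+G'BG_I=G'+G'(B+BG_IB)G' .
\end{equation}
In each case below we estimate one of the two norms in the definition of $g_I$. The other one
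is treated in the same way, with the factors in the opposite order.

\medskip
\noindent{\it Proof of Lemma \ref{resolvent}(i).}
If $p>a$ we cut at $p$. By \eqref{resid},
$$
\rho_cG_I\rho_{c'}=\rho_cG'\rho_{c'}+(\rho_cG_I\rho_p)\,\Gamma\,(\rho_pG'\rho_{c'}).
$$
On $(a,p]$ we have $\rho_{c'}\le\rho(q-p)$, and on $(p,b]$ we have $\rho_c\le\rho_p$. So both
$\rho_cG'\rho_{c'}$ and $\rho_pG'\rho_{c'}$ have norm at most
$g_{(p,b]}(p,c')+R\rho(q-p)$. Therefore
$$
g_I(c,c')\le C\lambda\big(g_{(p,b]}(p,c')+R\rho(q-p)\big),
$$
and this is trivially true if $p=a$. If $q<b$ we now cut $(p,b]$ at $q$. On $(q,b]$ we have
$\rho_p\le\rho(q-p)$, and on $(p,q]$ we have $\rho_{c'}\le\rho_q$. The same argument gives
$$
g_{(p,b]}(p,c')\le C\lambda\big(\tm((p,q])+R\rho(q-p)\big),
$$
which is trivially true if $q=b$. The two inequalities imply the claim. \qed

\medskip
\noindent{\it Proof of Lemma \ref{resolvent}(ii).}
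We cut at $c$. The last identity in \eqref{resid} gives
\begin{equation}\label{twosided}
\|\rho_aG_I\rho_b\|\le\|\rho_aG'\rho_b\|
+C\,(1+g_I(c,c))\,\|\rho_aG'\rho_c\|\,\|\rho_cG'\rho_b\| .
\end{equation}
We have $\rho_b\le\rho(|I_2|)$ on $I_1$, and $\rho_a\le\rho(|I_1|)$ on $I_2$. Hence the three
norms on the right are at most $\eta$, $\tm(I_1)+\eta$ and $\tm(I_2)+\eta$ respectively. \qed

\medskip
\noindent{\it Proof of Lemma \ref{product}.}
For the exponential weight, $\rho_b=e^{-\mu|I_2|}\rho_c$ on $I_1$ and
$\rho_a=e^{-\mu|I_1|}\rho_c$ on $I_2$. Therefore
\begin{gather*}
\|\rho_aG'\rho_b\|+e^{-\mu|I|}\le e^{-\mu|I_2|}\tm(I_1)+e^{-\mu|I_1|}\tm(I_2)+e^{-\mu|I|}
\le\tilde\tm(I_1)\,\tilde\tm(I_2),\\
\|\rho_aG'\rho_c\|\le(1+g_{I_2}(c,c))\,\tilde\tm(I_1),\qquad
\|\rho_cG'\rho_b\|\le(1+g_{I_1}(c,c))\,\tilde\tm(I_2).
\end{gather*}
Inserting these bounds in \eqref{twosided} proves the lemma. \qed

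\end{document}
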